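\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\RM}{\mathbb{R}}
\newcommand{\CM}{\mathbb{C}}
\newcommand{\HM}{\mathbb{H}}
\newcommand{\FM}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\spo}{\mathfrak{sp}(1)}
\newcommand{\TT}{\mathrm{T}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cyc}{\mathop{\mathfrak{S}}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
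\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}
\newtheorem{exa}[prop]{Example}
\numberwithin{equation}{section}

\title[Parallel skew-symmetric torsion]{The classification of geometries with parallel skew-symmetric torsion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify Riemannian manifolds carrying a metric connection with parallel skew-symmetric torsion, with no assumption on the dimension, the holonomy or the torsion. After splitting off holonomy irreducible factors, such a manifold is locally a bundle with naturally reductive fibre over a product of K\"ahler, hyperk\"ahler and quaternion-K\"ahler manifolds. The bundle is determined by commuting parallel vector fields on the fibre and by $\mathfrak{sp}(1)$-quotients of its transvection algebra. All such data occur, and they are determined by the geometry. In the complete simply connected case the description is global: the manifold is a quotient of a product of Sasakian manifolds, $3$-$(\alpha,\delta)$-Sasakian manifolds and a naturally reductive space. As an application we describe all Hermitian manifolds with parallel Bismut torsion.
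\end{abstract}

\subjclass[2020]{53B05, 53C25, 53C29}
\keywords{Parallel skew-symmetric torsion, naturally reductive spaces, Sasakian structures, quaternion-K\"ahler structures, Bismut connection}
\maketitle

\section{Introduction}

\subsection{Motivation}
A \emph{geometry with parallel skew-symmetric torsion}, or simply a \emph{geometry}, is a connected Riemannian manifold $(M,g)$ with a metric connection $\nabla$ whose torsion $T$ is a $\nabla$-parallel $3$-form. For $T=0$, the theorems of de Rham and Berger reduce the study of $M$ to symmetric spaces and to a short list of irreducible holonomy types. For $T\neq0$ the de Rham theorem fails, because the torsion may couple different summands of the holonomy representation. The aim of this paper is to determine all the ways in which this can happen.

\subsection{Examples}
The homogeneous examples are the naturally reductive spaces, on which the curvature $R$ of $\nabla$ is parallel too. Nearly K\"ahler $6$-manifolds and nearly parallel $\mathrm G_2$-manifolds \cite{FI} generically have irreducible holonomy. Sasakian manifolds \cite{FI}, $3$-$(\alpha,\delta)$-Sasakian manifolds \cite{AD} and twistor spaces of positive quaternion-K\"ahler manifolds have reducible holonomy, although they are not products.

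\subsection{Previous results}
The irreducible case was settled by Cleyton and Swann \cite{CS}, and completed by Moroianu and Schwahn \cite{MS1}. In the reducible case, Cleyton, Moroianu and Semmelmann \cite{CMS} constructed a local Riemannian submersion with naturally reductive fibres, and translated the problem into one about principal bundles with parallel curvature over the base. They solved it when the vertical distribution is spanned by parallel vector fields \cite[Thm.~8.1]{CMS}. Their submersion was generalized in \cite{MS1}.

Further classifications are known in dimension at most $6$ under various assumptions \cite{AFF}, for complete nearly K\"ahler manifolds \cite{Nagy}, for holonomy in $\mathrm G_2$ \cite{MSe}, and for closed torsion \cite{MS2}. The structure of naturally reductive spaces was determined by Storm \cite{Storm}. In Hermitian geometry, parallel Bismut torsion was studied in \cite{ZZ}, and classified under the additional assumption that the metric is pluriclosed \cite{BPT} or that the Bismut curvature is parallel \cite{BP}. The general problem is described as open in the introduction of \cite{MSe}.

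\subsection{Overview}
We solve the general problem, both locally (Theorem \ref{local}) and for complete simply connected manifolds (Theorem \ref{global}). Every geometry is, in a unique way, a product of irreducible geometries from the list of Cleyton and Swann and of a \emph{join}
\[
(S_1\times\dots\times S_r\times F)/A .
\]
Here $F$ is naturally reductive, each $S_\alpha$ is Sasakian or $3$-$(\alpha,\delta)$-Sasakian, and $A$ is a product of groups $\RM$, $\RM^3$ and $\mathrm{Sp}(1)$ which acts on the $S_\alpha$ by their Reeb flows. The action on $F$ is prescribed by commuting parallel vector fields and by homomorphisms from the transvection algebra of $F$ onto $\spo$. As in Berger's theorem, the K\"ahler, hyperk\"ahler and quaternion-K\"ahler bases of the $S_\alpha$ remain as free parameters, and so does the space $F$, for which \cite{Storm} applies.

The proof rests on two observations. The first, in \S\ref{sdec}, is that one should decompose the tangent space under the ideal of the holonomy algebra generated by $\nabla R$, rather than under the holonomy algebra as in \cite{CMS}. This moves all the homogeneous parts of the base into the fibre, and Schur's lemma then forces the mixed torsion to take values in $\mathrm{Im}\,\CM$ or $\mathrm{Im}\,\HM$. The second, in \S\ref{sdata}, is that the remaining equations become elementary when written in terms of Kostant's indefinite invariant form on the transvection algebra of the fibre.

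In \S\ref{sjoin} we construct the joins. In \S\ref{sclass} we identify a given geometry with a join by a development argument, which needs no regularity of the foliations involved. The application to the Bismut connection is in \S\ref{sherm}.

\section{Preliminaries}

\subsection{Connections with parallel skew-symmetric torsion}
We write $T(X,Y)=\nabla_XY-\nabla_YX-[X,Y]$ and $T(X,Y,Z)=g(T(X,Y),Z)$, so that $T=2\tau$ in the notation of \cite{CMS}. The curvature $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ of a geometry is pair symmetric \cite[Lemma 2.2]{CMS}, its values annihilate $T$, and
\begin{equation}\label{bianchi}
\cyc_{XYZ}R(X,Y)Z=\cyc_{XYZ}T(T(X,Y),Z),\qquad \cyc_{XYZ}(\nabla_XR)(Y,Z)=0 .
\end{equation}
The usual torsion term in the second identity vanishes, by pair symmetry and $R(U,W)\cdot T=0$. Differentiating the first identity shows that each $\nabla_XR$ is an \emph{algebraic curvature tensor}, that is, it has all the symmetries of a Riemannian curvature tensor.

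A geometry is called \emph{primitive} if its holonomy algebra acts irreducibly and $\nabla R\not\equiv0$. For a germ we require this on arbitrarily small neighbourhoods of the base point.

\begin{thm}[{\cite{CS}, \cite[Thm.~4.4]{MS1}}]\label{irr}
A primitive geometry is locally one of the following: an irreducible Riemannian manifold which is not locally symmetric, with $T=0$; a $3$-manifold with $T$ a non-zero constant multiple of the volume form; a strict nearly K\"ahler $6$-manifold or a nearly parallel $\mathrm G_2$-manifold, with its canonical connection.
\end{thm}

\subsection{Naturally reductive spaces}
A \emph{Kostant triple} $(\fg,B,\fk)$ consists of a real Lie algebra $\fg$, a non-degenerate invariant symmetric bilinear form $B$ and a subalgebra $\fk$, such that $B$ is positive definite on $\fv:=\fk^\perp$ and $\fk$ acts faithfully on $\fv$. Then $\fg=\fk\oplus\fv$. Moreover $\fv$ generates $\fg$, since the orthogonal complement of $\fv+[\fv,\fv]$ lies in $\fk$ and acts trivially on $\fv$.

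By Nomizu \cite{Nom} and Kostant \cite{Kos}, Kostant triples correspond bijectively to germs $(F,o)$ of geometries with parallel curvature. One has $\fv=\TT_oF$ and $\fk=R(\Lambda^2\fv)$, and for $v,w\in\fv$, $k\in\fk$,
\begin{equation}\label{nomizu}
[v,w]=-R(v,w)-T(v,w),\qquad B(R(v,w),k)=-g(kv,w).
\end{equation}
Each $x\in\fg$ induces a vector field $x^F$ preserving the metric and the connection, with
\begin{equation}\label{killing}
[x^F,y^F]=-[x,y]^F,\qquad x^F_o=x_\fv,\qquad \nabla_vx^F=-[v,x]_\fv .
\end{equation}
If $F$ is complete and simply connected, then $F=G/K$ with $\mathrm{Lie}(G)=\fg$ and $\mathrm{Lie}(K)=\fk$ \cite{AS}.

\subsection{Sasakian blocks}\label{sblocks}
It is convenient to treat Sasakian and $3$-$(\alpha,\delta)$-Sasakian manifolds together. Let $\FM$ be $\CM$ or $\HM$, and let $\fc:=\mathrm{Im}\,\FM$, with the commutator bracket and the standard scalar product $\la\cdot,\cdot\ra$. Let $\kappa\in\RM$, with $\kappa=0$ if $\FM=\CM$.

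\begin{defn}
A \emph{block of type $(\FM,\kappa)$} is a connected manifold $S$ endowed with:
\begin{itemize}
\item a form $\eta\in\Omega^1(S,\fc)$ and vector fields $\xi_a$, linear in $a\in\fc$, with $\eta(\xi_a)=a$;
\item a metric $h$ and a metric connection $D$ on the bundle $\cH:=\ker\eta\neq0$;
\item a unital algebra morphism $a\mapsto J_a$ from $\FM$ to $\Gamma(\mathrm{End}\,\cH)$, with $J_a$ skew-symmetric for $a\in\fc$.
\end{itemize}
We put $U^\cH:=U-\xi_{\eta(U)}$, define $\omega\in\Omega^2(S,\fc)$ by $\la\omega(U,W),a\ra=h(J_aU^\cH,W^\cH)$, and require
\begin{gather}
D_UW^\cH-D_WU^\cH=[U,W]^\cH,\tag{B1}\\
D_UJ_b=\kappa J_{[\eta(U),b]},\tag{B2}\\
\dd\eta(U,W)+\kappa[\eta(U),\eta(W)]=-\omega(U,W).\tag{B3}
\end{gather}
The block is \emph{complete} if the metric $h+|\eta|^2$ is complete.
\end{defn}

By these axioms the $\xi_a$ are Killing fields for $h+|\eta|^2$ which preserve $\cH$, and
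\begin{equation}\label{reeb}
[\xi_a,\xi_b]=\kappa\,\xi_{[a,b]},\qquad \cL_{\xi_a}J_b=\kappa J_{[a,b]} .
\end{equation}
By (B1), they span a Riemannian foliation, and $D$ is the pull-back of the Levi-Civita connection of the local leaf space $N$, called the \emph{base}. If $\FM=\CM$, then $N$ is K\"ahler. If $\FM=\HM$, the $J_b$ span a parallel quaternionic structure on $N^{4m}$, and (B2), (B3) give
\begin{equation}\label{qk}
[R^N(X,Y),J_b]=-\kappa J_{[\omega(X,Y),b]} .
\end{equation}
This means that $N$ is hyperk\"ahler if $\kappa=0$, and quaternion-K\"ahler with $\mathrm{Ric}=2(m+2)\kappa\,h$ otherwise (anti-self-dual Einstein if $m=1$).

Conversely, every germ of such a manifold $N$, with a choice of $J$ at the base point, is the base of a unique germ of block. For $\kappa=0$ this is $N\times\fc$ with $\eta=\dd t+\lambda$, where $\dd\lambda=-\omega$; the form $\lambda$ is unique up to a change of the coordinate $t$. For $\kappa\ne0$, (B2) identifies $S$ locally with the Konishi bundle of quaternionic frames of $N$, and $\kappa\eta$ with its connection form. Thus, up to constant rescalings, blocks are Sasakian manifolds for $\FM=\CM$, and $3$-$(\alpha,\delta)$-Sasakian manifolds with $\kappa=2\alpha\delta$ for $\FM=\HM$; compare \cite{ADS} and the appendix of \cite{CMS}.

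A block is called \emph{primitive} if $D$ has irreducible holonomy algebra and non-parallel curvature. For germs, this says that $N$ is irreducible and not locally symmetric.

\section{The curvature decomposition}\label{sdec}

\subsection{Adapted splittings}
A parallel orthogonal splitting $\TT M=\cV\oplus\cH_1\oplus\dots\oplus\cH_r$ of a geometry is \emph{adapted} if $T$ is a section of $\Lambda^3\cV\oplus\bigoplus_\alpha\cV\otimes\Lambda^2\cH_\alpha$. We denote the components of a vector $U$ by $U^\cV$ and $U^\alpha$, and set
\[
L^\alpha_U:=T(U^\cV,\cdot)|_{\cH_\alpha}\in\so(\cH_\alpha),\qquad D:=\nabla-L^\alpha\quad\text{on }\cH_\alpha .
\]
The distributions $\cV$ and $\cH_\alpha^\perp$ are parallel and closed under $T$, hence integrable and totally geodesic. The curvature of a leaf of $\cV$ is the restriction of the component $R^\cV\in\mathrm{Sym}^2\Lambda^2\cV$ of $R$. The first part of the next lemma is a variant of \cite[Lemma 3.7]{CMS}.

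\begin{lem}\label{transverse}
The foliation tangent to $\cH_\alpha^\perp$ is Riemannian, and $D$ is the pull-back of the Levi-Civita connection of its local leaf space $N_\alpha$. The curvature $R^\alpha\in\mathrm{Sym}^2\Lambda^2\cH_\alpha$ of $D$ satisfies
\begin{equation}\label{curv}
R(U,W)|_{\cH_\alpha}=R^\alpha(U,W)+L^\alpha_{T(U,W)}-[L^\alpha_U,L^\alpha_W].
\end{equation}
Consequently
\begin{equation}\label{curvsum}
R=\sum_\alpha R^\alpha+R^\cV+R^T,
\end{equation}
where $R^T$ is a universal algebraic expression in $g$, $T$ and the splitting.
\end{lem}

\begin{proof}
The connection $D$ is metric. Since $T(U,W)^\alpha=L^\alpha_UW^\alpha-L^\alpha_WU^\alpha$, we have
\begin{equation}\label{tfree}
D_UW^\alpha-D_WU^\alpha=[U,W]^\alpha .
\end{equation}
In particular $D_UX=[U,X]^\alpha$ for sections $U$ of $\cH_\alpha^\perp$ and $X$ of $\cH_\alpha$. Hence the metric of $\cH_\alpha$ is projectable, and $D$ is the transverse Levi-Civita connection. Formula \eqref{curv} is the curvature of $D=\nabla-L^\alpha$, computed using $\nabla L^\alpha=0$. By pair symmetry, $R$ is a section of $\mathrm{Sym}^2(\Lambda^2\cV\oplus\bigoplus_\alpha\Lambda^2\cH_\alpha)$, so \eqref{curv} determines all its components other than $R^\cV$.
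\end{proof}

For a path $c$ starting at $o$, let $x(t)\in(\cH_\alpha)_o$ and $\mathcal R(t)$ be obtained from $\dot c(t)^\alpha$ and $R^\alpha_{c(t)}$ by $D$-parallel transport along $c$ back to $o$. We call $x$ the \emph{$\alpha$-development} of $c$.

\begin{lem}\label{develop}
Two paths starting at $o$ with the same $\alpha$-development have the same $\mathcal R(t)$, provided that both stay in a small neighbourhood of $o$, or that $M$ is complete.
\end{lem}

\begin{proof}
In the first case both paths project onto the same path in $N_\alpha$.

In the second case we use Molino's lifted foliation \cite{Mol}. Let $O$ be the orthonormal frame bundle of $\cH_\alpha$, foliated by the $D$-horizontal lift of $\cH_\alpha^\perp$. Locally the leaves are the fibres of the projection onto the frame bundle of $N_\alpha$, so $R^\alpha$, viewed as a function on $O$, is constant along leaves.

Fix a frame $u_0$ at $o$, and use it to view $x(t)$ as an element of $\RM^d$. Let $Z_t$ be the horizontal vector field on $O$ whose value at $u$ lifts $u\,x(t)\in\cH_\alpha$. It is locally projectable to the frame bundle of $N_\alpha$, so its flow $\phi_t$ preserves the foliation. This flow is globally defined, since $M$ is complete and the fibres of $O\to M$ are compact. If $u(t)$ is the horizontal lift through $u_0$ of a path with $\alpha$-development $x$, then $\dot u-Z_t$ is tangent to the leaves. Hence $\phi_t^{-1}(u(t))$ stays in the leaf of $u_0$. Thus $u(t)$ lies in the leaf of $\phi_t(u_0)$, which depends only on $x$.
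\end{proof}

\subsection{The ideal generated by $\nabla R$}
Let $M$ be a simply connected geometry and $o\in M$. Let $\fb=\fb(M)\subset\so(\TT_oM)$ be the span of the parallel translates to $o$, along all paths, of the endomorphisms $(\nabla_XR)(Y,Z)$. This is a holonomy invariant subspace of the holonomy algebra, hence an ideal. For a germ, we compute $\fb$ on a neighbourhood for which its dimension is minimal. The algebra $\fb$ of a product is the direct sum of those of the factors.

\begin{lem}\label{split}
There is a unique orthogonal decomposition $\TT_oM=V_0\oplus\bigoplus_\alpha V_\alpha$ such that $\fb=\bigoplus_\alpha\fb_\alpha$, where $0\ne\fb_\alpha\subset\so(V_\alpha)$ acts irreducibly on $V_\alpha$. It is holonomy invariant.
\end{lem}

\begin{proof}
Let $V_0$ be the fixed space of $\fb$, and decompose $V_0^\perp$ into irreducible summands $V_\alpha$. By definition, $\fb$ is spanned by the values of a family of algebraic curvature tensors $K$. By pair symmetry, $K(X,Y)=0$ if $X\in V_0$, or if $X$ and $Y$ lie in different summands. For $X,Y\in V_\alpha$ and $Z\perp V_\alpha$, the Bianchi identity then gives $K(X,Y)Z=0$. So $\fb=\bigoplus\fb_\alpha$. The $V_\alpha$ are pairwise inequivalent, hence unique. The holonomy group normalizes $\fb$ and is connected, so it preserves each of them.
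\end{proof}

The resulting parallel splitting $\TT M=\cV\oplus\bigoplus_\alpha\cH_\alpha$, with $\cV_o=V_0$, will be called the \emph{curvature decomposition}. The lemma shows that $M$ is primitive if and only if $\fb$ is non-zero and irreducible. The same construction applied to $D$ and its curvature defines an algebra $\fb(S)$ for every simply connected block $S$, and $S$ is primitive if and only if $\fb(S)$ is irreducible.

\begin{defn}
A geometry is \emph{reduced} if its curvature decomposition is adapted and, for each $\alpha$, the unital algebra $\cA_\alpha\subset\mathrm{End}\,\cH_\alpha$ generated by the $L^\alpha_U$ is isomorphic at each point to $\FM_\alpha=\CM$ or $\HM$.
\end{defn}

The next proof adapts the arguments of \cite[Lemmas 3.4, 3.9 and 6.2]{CMS} to the algebra $\fb$.

\begin{prop}\label{reduce}
Every geometry is locally a product of primitive geometries and of a reduced one. This holds globally if it is complete and simply connected. On a reduced geometry $\nabla R^\cV=0$, and the skew-symmetric elements of $\cA_\alpha$ are those corresponding to $\fc_\alpha:=\mathrm{Im}\,\FM_\alpha$.
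\end{prop}

\begin{proof}
The algebra $\fb_\alpha$ annihilates $T$, acts trivially on $V_\alpha^\perp$ and has no fixed vector in $V_\alpha$. So $T$ has no component in $V_\alpha\otimes\Lambda^2V_\alpha^\perp$, that is,
\[
T\in\Lambda^3V_0\oplus\bigoplus_\alpha\big((V_0\otimes\Lambda^2V_\alpha)\oplus\Lambda^3V_\alpha\big).
\]
For $v\in V_0$, the endomorphism $L^\alpha_v=T(v,\cdot)|_{V_\alpha}$ commutes with $\fb_\alpha$. By Schur's lemma the commutant of $\fb_\alpha$ is a division algebra. Its symmetric elements are scalars, so its skew-symmetric elements are multiples of complex structures. Hence $\cA_\alpha$ is $\RM$, $\CM$ or $\HM$, and transposition acts on it as conjugation.

If $\cA_\alpha=\RM$, then $T\in\Lambda^3\cH_\alpha\oplus\Lambda^3\cH_\alpha^\perp$. In this case $\cH_\alpha$ is parallel for the Levi-Civita connection and splits off a factor \cite[Lemma 3.2]{CMS}, globally in the complete case by de Rham's theorem. This factor is primitive.

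Otherwise some $L^\alpha_v$ is a complex structure. Taking the scalar product of the first identity in \eqref{bianchi} with $v$, for $X,Y,Z\in V_\alpha$, gives $\cyc T(X,Y,L^\alpha_vZ)=0$. A complex structure acts on $3$-forms with eigenvalues $\pm i,\pm3i$, so the $\Lambda^3V_\alpha$-component of $T$ vanishes. The factor which remains after removing all summands with $\cA_\alpha=\RM$ is therefore reduced. Finally, the values of $\nabla R$ annihilate $\cV$, whence $\nabla R^\cV=0$.
\end{proof}

\section{Coupling data}\label{sdata}

\subsection{Definition}
Let $(\fg,B,\fk)$ be a Kostant triple and $\psi:\fg\to\mathrm{Im}\,\HM=\spo$ a surjective Lie algebra morphism. Define its adjoint by $B(\psi^*a,x)=\la a,\psi x\ra$. The invariance of both forms gives $[x,\psi^*a]=\psi^*[\psi x,a]$. Hence $\psi\psi^*$ commutes with the adjoint representation of $\spo$, and for some $\kappa\in\RM$,
\begin{equation}\label{kappa}
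\psi\psi^*=\kappa\,\mathrm{id},\qquad[\psi^*a,\psi^*b]=\kappa\,\psi^*[a,b].
\end{equation}

\begin{defn}\label{datum}
A \emph{coupling datum} $\cD$ is a Kostant triple $(\fg,B,\fk)$ together with $r\ge0$ couplings, indexed by $\alpha$. Each of them is either
\begin{itemize}
\item \emph{complex}: a non-zero vector $z_\alpha\in\fv$ with $[\fk,z_\alpha]=0$, or
\item \emph{quaternionic}: a surjective Lie algebra morphism $\psi_\alpha:\fg\to\spo$.
\end{itemize}
We require $[z_\alpha,z_\beta]=0$ and $\psi_\beta\psi_\alpha^*=0$ for $\alpha\ne\beta$. The \emph{type} $(\FM_\alpha,\kappa_\alpha)$ of a coupling is $(\CM,0)$ in the first case, and $(\HM,\kappa)$ with $\kappa$ given by \eqref{kappa} in the second.
\end{defn}

For a complex coupling, the invariance of $B$ gives $[z_\alpha,\fv]\subset\fv$.

\begin{rem}\label{explicit}
The quaternionic couplings are easy to list. Up to automorphisms of $\HM$, they are the projections onto the $\spo$-summands of the semisimple algebra $\fg/\mathrm{rad}\,\fg$. If $\kappa\neq0$, then $\psi^*(\spo)$ is an ideal of $\fg$ isomorphic to $\spo$. If $\kappa=0$, it is an isotropic abelian ideal. If $\psi_\beta\psi_\alpha^*\ne0$, this map is an isomorphism of $\fg$-modules, so $\ker\psi_\alpha=\ker\psi_\beta$ and $\kappa_\alpha\ne0$. The condition $\psi_\beta\psi_\alpha^*=0$ therefore only says that \emph{no summand with $\kappa\ne0$ is used twice}.
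\end{rem}

\subsection{The datum of a reduced geometry}
Let $M$ be a simply connected reduced geometry and $o\in M$. The leaf of $\cV$ through $o$ has parallel torsion and curvature, so it defines a Kostant triple with $\fv=\cV_o$. Choose algebra isomorphisms $J=J^\alpha:\FM_\alpha\to(\cA_\alpha)_o$, and define $\mu_\alpha:\fv\to\fc_\alpha$ by
\[
L^\alpha_v=-J_{\mu_\alpha v}.
\]
For $X,Y\in\cH_\alpha$ define $\omega(X,Y)\in\fc_\alpha$ by $\la\omega(X,Y),a\ra=g(J_aX,Y)$. The values of $\omega$ span $\fc_\alpha$, and $T(X,Y)=-\mu_\alpha^*\omega(X,Y)$.

\begin{prop}\label{extract}
There is a unique coupling datum on this Kostant triple such that $\mu_\alpha=g(z_\alpha,\cdot)\,i$ if $\FM_\alpha=\CM$, and $\mu_\alpha=\psi_\alpha|_\fv$ if $\FM_\alpha=\HM$. In the latter case $R^\alpha$ satisfies \eqref{qk} with $\kappa=\kappa_\alpha$.
\end{prop}

\begin{proof}
Uniqueness holds because $\fv$ generates $\fg$. Since $R(U,W)$ annihilates $T$,
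\begin{equation}\label{inv}
[R(U,W)|_{\cH_\beta},J_{\mu_\beta v}]=J_{\mu_\beta(R(U,W)v)}\qquad\text{for all }v\in\fv .
\end{equation}
We exploit this identity first for vertical, then for horizontal $U,W$.

\smallskip
\textbf{Step 1.} For $v,w\in\fv$, \eqref{curv} and \eqref{nomizu} give
\begin{equation}\label{rho}
R(v,w)|_{\cH_\alpha}=J_{\rho_\alpha(v,w)},\qquad \rho_\alpha(v,w):=\mu_\alpha[v,w]_\fv-[\mu_\alpha v,\mu_\alpha w].
\end{equation}
By \eqref{inv}, for every $k\in\fk=R^\cV(\Lambda^2\fv)$ there is some $b\in\fc_\alpha$ such that
\begin{equation}\label{bk}
[b,\mu_\alpha v]=\mu_\alpha(kv)\qquad\text{for all }v\in\fv ,
\end{equation}
and for $k=R^\cV(v,w)$ one can take $b=\rho_\alpha(v,w)$. If $\FM_\alpha=\CM$, this says that $[\fk,z_\alpha]=0$.

If $\FM_\alpha=\HM$, then $\mu_\alpha(\fv)$ has dimension at least $2$, so its centralizer in $\spo$ is zero. Hence $b$ is unique, and we set $\psi_\alpha(k+v):=b+\mu_\alpha v$. By uniqueness $\psi_\alpha|_\fk$ is a morphism, and \eqref{bk} says that $\psi_\alpha$ preserves the brackets $[k,v]$. Finally,
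\[
\psi_\alpha[v,w]=-\rho_\alpha(v,w)+\mu_\alpha[v,w]_\fv=[\psi_\alpha v,\psi_\alpha w].
\]
So $\psi_\alpha$ is a morphism. It is onto, since $\spo$ has no $2$-dimensional subalgebra.

\smallskip
\textbf{Step 2.} Let $X,Y\in\cH_\alpha$ and $a:=\omega(X,Y)$. Pair symmetry and \eqref{rho} give $g(R(X,Y)v,w)=\la\rho_\alpha(v,w),a\ra$. In the complex case this equals $\la a,i\ra B([z_\alpha,v],w)$. In the quaternionic case it equals $B(R^\cV(v,w),\psi_\alpha^*a)$. By \eqref{nomizu} we obtain
\begin{equation}\label{rxyv}
R(X,Y)|_\fv=\la a,i\ra\,\ad\,z_\alpha,\qquad\text{respectively}\qquad R(X,Y)|_\fv=-(\psi_\alpha^*a)_\fk .
\end{equation}
On the other hand, \eqref{curv} gives
\begin{equation}\label{rxyh}
R(X,Y)|_{\cH_\beta}=R^\beta(X,Y)+J_{\mu_\beta\mu_\alpha^*a},
\end{equation}
where $R^\beta(X,Y)=0$ for $\beta\ne\alpha$.

If $\alpha\ne\beta$ are both complex, \eqref{inv} now reads $B(z_\beta,[z_\alpha,v])=0$ for all $v\in\fv$. Since $[z_\alpha,z_\beta]\in\fv$, we get $[z_\alpha,z_\beta]=0$.

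If $\alpha$ and $\beta$ are both quaternionic, put $x:=\psi_\alpha^*a$, so that $\mu_\alpha^*a=x_\fv$. Then \eqref{inv} reads
\[
[R^\beta(X,Y),J_b]+J_{[\psi_\beta x_\fv,b]}=-J_{[\psi_\beta x_\fk,b]}
\]
for $b\in\mu_\beta(\fv)$. These elements generate $\HM$, so for all $b\in\spo$,
\begin{equation}\label{qq}
[R^\beta(X,Y),J_b]=-J_{[\psi_\beta\psi_\alpha^*a,\,b]} .
\end{equation}
For $\beta\ne\alpha$ this gives $\psi_\beta\psi_\alpha^*=0$, and for $\beta=\alpha$ it is \eqref{qk}.
\end{proof}

The proposition applies at every point and for every choice of $J$. The constants $\kappa_\alpha$ do not depend on these choices, because $T$ and $R^\cV$ are parallel.

\subsection{The blocks of a reduced geometry}
Let $\iota$ be a map from a block $S$ to $M$. We say that $\iota$ \emph{realizes} $\cH_\alpha$ if $\cH$ is identified with $\iota^*\cH_\alpha$, compatibly with the metrics and the connections $D$, in such a way that $U^\cH=(\iota_*U)^\alpha$.

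\begin{prop}\label{blocks}
For each $\alpha$ there are a canonical simply connected pointed block $S_\alpha$ of type $(\FM_\alpha,\kappa_\alpha)$ and a map $\iota_\alpha:S_\alpha\to M$ realizing $\cH_\alpha$. This map sends the base point to $o$, where it matches the two structures $J$. If $M$ is complete, so is $S_\alpha$.
\end{prop}

\begin{proof}
We drop the index $\alpha$ from $\FM,\cA,\mu,\psi,\kappa$, and write $\zeta_a:=\mu^*a\in\cV$.

If $\FM=\CM$, then $J_i$ and $\zeta_i$ extend to parallel sections over $M$, and $DJ_i=0$. The parallel distribution $\mathcal S:=\cH_\alpha\oplus\RM\zeta_i$ is closed under $T$, hence integrable. On a leaf put $\xi_a:=\zeta_a$ and define $\eta$ by $U^\cV=\zeta_{\eta(U)}$. As $\eta$ is parallel, $\dd\eta=\eta\circ T=-\omega$. Together with \eqref{tfree}, this shows that the leaf is a block.

If $\FM=\HM$, let $p:Q\to M$ be the $\mathrm{SO}(3)$-bundle of algebra isomorphisms $J:\HM\to\cA_x$, $x\in M$. Then $J_b$ and $\zeta_b$ are tautological sections of $p^*\cA$ and $p^*\cV$. Both $\nabla$ and $D=\nabla+J_\mu$ preserve $\cA$. Define the connection form $\theta\in\Omega^1(Q,\spo)$ by $D_UJ_b=J_{[\theta(U),b]}$. The bundle map $J_b\mapsto\zeta_b$ is $\nabla$-parallel, being a multiple of the adjoint of $L^\alpha$. This and \eqref{qk} give
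\begin{equation}\label{theta}
\nabla_U\zeta_b=\zeta_{[\theta(U)-\mu(U),\,b]},\qquad \dd\theta(U,W)+[\theta(U),\theta(W)]=-\kappa\,\omega(U,W),
\end{equation}
where $\mu$ and $\omega$ are evaluated on the components of $p_*U$, $p_*W$ in $\cV$ and $\cH_\alpha$ respectively.

The map $a\mapsto(\zeta_a,\kappa a)$ is injective. Indeed, if $\kappa=0$ and $\zeta_a=0$, then $\psi^*a\in\fk$. So $[\psi^*a,\fv]$ lies both in $\fv$ and in the isotropic ideal $\psi^*(\spo)$, and thus vanishes. Faithfulness gives $a=0$. We may therefore define a distribution $\mathcal S\subset\TT Q$ and a map $\eta:\mathcal S\to\spo$ by
\[
U\in\mathcal S\ \text{ and }\ \eta(U)=a\quad\Longleftrightarrow\quad p_*U\in\cH_\alpha+\zeta_a\ \text{ and }\ \theta(U)=\kappa a .
\]

Let $U,W$ be sections of $\mathcal S$ with $\eta(U)=a$ and $\eta(W)=b$ constant. The vector
\[
p_*[U,W]=\nabla_Up_*W-\nabla_Wp_*U-T(p_*U,p_*W)
\]
lies in $\cH_\alpha\oplus\cV$. At a given point of $Q$ write $\psi^*a=k_a+\zeta_a$ with $k_a\in\fk$. Then $\theta(U)-\mu(U)=\psi k_a$, so $\nabla_U\zeta_b=k_a\zeta_b$ by \eqref{theta}. Using \eqref{nomizu} and \eqref{kappa}, we get
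\begin{align*}
(p_*[U,W])^\cV&=k_a\zeta_b-k_b\zeta_a-T(\zeta_a,\zeta_b)+\zeta_{\omega(U,W)}\\
&=[\psi^*a,\psi^*b]_\fv+\zeta_{\omega(U,W)}=\zeta_c,\qquad\text{where } c:=\kappa[a,b]+\omega(U,W).
\end{align*}
By \eqref{theta} we also have $\theta([U,W])=-\dd\theta(U,W)=\kappa c$. So $\mathcal S$ is involutive and $\eta([U,W])=c$, which is (B3). Let $\xi_a\in\mathcal S$ be given by $p_*\xi_a=\zeta_a$ and $\eta(\xi_a)=a$. Then (B1) follows from \eqref{tfree}, and (B2) from $\theta=\kappa\eta$ on $\mathcal S$.

In both cases, let $S_\alpha$ be the universal cover of the leaf of $\mathcal S$ through $o$, respectively through $J^\alpha\in Q_o$. If $M$ is complete, so is $(Q,p^*g+|\theta|^2)$, and the leaves are complete for the induced metric. As $L^\alpha$ has constant norm, the induced metric is bounded above by a constant multiple of $h+|\eta|^2$. So the latter is complete too.
\end{proof}

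\section{The inverse construction}\label{sjoin}

Let $\cD$ be a coupling datum, $F$ the naturally reductive space of its Kostant triple, and $S_\alpha$ arbitrary pointed blocks of the types $(\FM_\alpha,\kappa_\alpha)$. We define vector fields $\zeta^\alpha_a$ on $F$, linear in $a\in\fc_\alpha$. For a complex coupling, $\zeta^\alpha_i$ is the $\fg$-invariant, hence parallel, vector field with value $z_\alpha$ at $o$. For a quaternionic coupling, $\zeta_a^\alpha:=(\psi_\alpha^*a)^F$. Define $\mu_\alpha\in\Omega^1(F,\fc_\alpha)$ by $\la\mu_\alpha,a\ra=g(\zeta^\alpha_a,\cdot)$.

\begin{lem}\label{fibre}
The fields $\zeta_a^\alpha$ preserve the metric and the connection of $F$, and commute with $\zeta_b^\beta$ for $\beta\ne\alpha$. Moreover
\begin{equation}\label{zeta}
[\zeta_a^\alpha,\zeta_b^\alpha]=-\kappa_\alpha\zeta^\alpha_{[a,b]},\qquad \cL_{\zeta^\alpha_a}\mu_\alpha=\kappa_\alpha[a,\mu_\alpha],\qquad(\nabla^F_v\mu_\alpha)(w)=[\mu_\alpha v,\mu_\alpha w].
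\end{equation}
\end{lem}

\begin{proof}
For a complex coupling both sides of each equation vanish. The Lie derivative along $\zeta^\alpha_i$ acts on parallel tensors at $o$ as $-T(z_\alpha,\cdot)=\ad\,z_\alpha|_\fv$. Since $\ad\,z_\alpha$ is a skew-symmetric derivation of $\fg$ preserving $\fv$, it annihilates $g$ and $T^F$. The field $\zeta^\alpha_i$ commutes with all $x^F$. Its bracket with another field of the same kind is parallel, with value $[z_\alpha,z_\beta]=0$ at $o$.

For quaternionic couplings, \eqref{killing} gives $[x^F,\zeta^\alpha_b]=-\zeta^\alpha_{[\psi_\alpha x,b]}$, and so $\cL_{x^F}\mu_\alpha=[\psi_\alpha x,\mu_\alpha]$. Taking $x=\psi_\beta^*a$ yields the commutation statement and the first two equations. It also shows that the flows of the $x^F$ change $\mu_\alpha$ by constant automorphisms of $\spo$, so it suffices to check the last equation at $o$. There,
\[
g(\nabla^F_v\zeta^\alpha_a,w)=-B([v,\psi_\alpha^*a],w)=B(\psi_\alpha^*a,[v,w])=\la a,[\psi_\alpha v,\psi_\alpha w]\ra .\qedhere
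\]
\end{proof}

On $P:=S_1\times\dots\times S_r\times F$ consider the vector fields
\[
\hat a:=\xi^\alpha_a-\zeta^\alpha_a,\qquad a\in\fc_\alpha .
\]
By \eqref{reeb} and Lemma \ref{fibre}, they define a free infinitesimal action of $\mathfrak a:=\bigoplus_\alpha\fc_\alpha$, where $\fc_\alpha$ carries the bracket $\kappa_\alpha[\cdot,\cdot]$. The Euclidean subbundle
\[
E:=\cH_1\oplus\dots\oplus\cH_r\oplus\TT F\subset\TT P
\]
is invariant and complementary to the orbits. Let $\sigma:\TT P\to E$ be the projection along the orbits, so that $\sigma\xi^\alpha_a=\zeta^\alpha_a$.

\begin{defn}
The \emph{join} $\mathcal J(\cD;S_1,\dots,S_r)$ is the local orbit space of $\mathfrak a$, with the metric induced from $E$.
\end{defn}

The name is borrowed from the join of Sasakian manifolds \cite{BGO}, which corresponds to $F=\RM$. The next result is a counterpart of \cite[Thm.~5.1]{CMS}, and we prove it directly.

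\begin{thm}\label{join}
The join is a geometry, with torsion
\begin{equation}\label{tjoin}
T(U,W,W')=T^F(U,W,W')-\sum_\alpha\cyc_{UWW'}\la\mu_\alpha(U),\omega_\alpha(W,W')\ra .
\end{equation}
The splitting induced by that of $E$ is adapted, $R^\cV$ is parallel and equal to the curvature of $F$, and the connection $D$ on $\cH_\alpha$ is that of $S_\alpha$.
\end{thm}

\begin{proof}
Let $\nabla^0$ be the connection on $E$ given by the connections $D$ of the blocks and by $\nabla^F$. Put $L_U:=-\sum_\alpha J^\alpha_{\mu_\alpha(U)}\in\so(E)$ for $U\in E$. By \eqref{reeb} and Lemma \ref{fibre}, the fields $\hat a$ preserve $\nabla^0$ and $L$. Vector fields on the join correspond to invariant sections $U,W$ of $E$, with bracket $\sigma[U,W]$. So
\[
\nabla_UW:=\nabla^0_UW+L_UW
\]
defines a metric connection on the join. By (B3) we have $\eta_\alpha([U,W])=\omega_\alpha(U,W)$. Together with (B1), this shows that the torsion of $\nabla$ is
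\[
T^F(U,W)+L_UW-L_WU-\sum_\alpha\zeta^\alpha_{\omega_\alpha(U,W)},
\]
which is the $3$-form \eqref{tjoin}.

The splitting of $E$ and the tensors $T^F$, $R^F$ are $\nabla$-parallel, since $L_U$ preserves each $\cH_\alpha$ and vanishes on $\TT F$. By (B2), the $J^\alpha_b$ are $\nabla^0$-parallel in the directions of $E$. Hence \eqref{zeta} gives, on $\cH_\alpha$,
\[
(\nabla_UL)_w=(\nabla^0_UL)_w+[L_U,L_w]=-J^\alpha_{(\nabla^F_U\mu_\alpha)(w)}+J^\alpha_{[\mu_\alpha U,\mu_\alpha w]}=0 .
\]
Thus $\nabla T=0$. The slices $\{s\}\times F$ project onto the leaves of $\cV$, preserving the connection, so $R^\cV=R^F$. Finally, the local leaf space of $\cH_\alpha^\perp$ is the base of $S_\alpha$, so both connections $D$ are pulled back from the Levi-Civita connection of this base.
\end{proof}

Suppose now that $F$ and the $S_\alpha$ are complete and simply connected. The $\hat a$ are Killing fields of the complete product metric of $P$. So they integrate to an action of the simply connected group $A$ with Lie algebra $\mathfrak a$. We call the join \emph{regular} if $A$, divided by the kernel of this action, acts freely and properly. In that case we use the word join for the manifold $P/A$.

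\begin{lem}\label{complete}
A regular join is complete and simply connected.
\end{lem}

\begin{proof}
The map $P\to P/A$ is a principal bundle with connected fibres and simply connected total space, and $E$ is a principal connection on it. A path $[0,1)\to P/A$ of finite length has a horizontal lift of the same length. The lift converges, and hence so does the path.
\end{proof}

\begin{lem}\label{bjoin}
For a germ of join, or a regular join, one has $\fb=\bigoplus_\alpha\fb(S_\alpha)$.
\end{lem}

\begin{proof}
By \eqref{curvsum}, $\nabla R=\sum_\alpha\nabla R^\alpha$. For $X\in\cH_\alpha$ we have $\nabla_XR^\alpha=D_XR^\alpha$. For $U\perp\cH_\alpha$ we have $D_UR^\alpha=0$. We also have $\nabla_UR^\alpha=0$, by the second identity in \eqref{bianchi}, because $R$ vanishes on $\cH_\alpha\wedge\cH_\alpha^\perp$. So $\nabla R=\sum_\alpha DR^\alpha$. The values of this tensor annihilate $T$ and $\cV$, hence commute with the $\cA_\alpha$. On the commutant of $\cA_\alpha$ in $\mathrm{End}\,\cH_\alpha$ the connections $\nabla$ and $D$ coincide, so they define the same parallel translates.
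\end{proof}

\begin{exa}
For $F=\RM^m$, complex couplings give the abelian bundles over products of K\"ahler manifolds in \cite[Thm.~8.1]{CMS}. For $\fg=\spo$ and $\psi=\mathrm{id}$, the choices $\fk=0$ and $\fk=\RM i$ give the Konishi bundles and twistor spaces of positive quaternion-K\"ahler manifolds. For $\fk=0$ one may add a complex coupling $z\in\spo$, and obtain an $\mathrm{Sp}(1)$-bundle over the product of such a manifold with an arbitrary K\"ahler manifold.

For an example with $\kappa=0$, let $W$ be any orthogonal representation of $\spo$. Let $\fg=\spo\oplus W\oplus\spo^*$ be the double extension of $W$, with $B$ negative definite on $\fk=\spo$. The projection $\fg\to\spo$ is a coupling with $\kappa=0$. It may be used any number of times, which gives geometries over arbitrary products of hyperk\"ahler manifolds.
\end{exa}

\section{The classification}\label{sclass}

An automorphism $u$ of $\FM_\alpha$ acts simultaneously on a block and on its coupling. It replaces $(\eta,\xi,J)$ by $(u\eta,\xi\circ u^{-1},J\circ u^{-1})$ and $\mu_\alpha$ by $u\mu_\alpha$, and does not change the join. We call two collections $(M_1,\dots,M_s;\cD;S_1,\dots,S_r)$ of pointed geometries, data and pointed blocks \emph{equivalent} if they become isomorphic after such changes and after reordering.

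\begin{thm}\label{local}
Every germ of Riemannian manifold with a metric connection with parallel skew-symmetric torsion is isomorphic to
\begin{equation}\label{normal}
M_1\times\dots\times M_s\times\mathcal J(\cD;S_1,\dots,S_r),\qquad r,s\ge0 .
\end{equation}
Here the $M_j$ are primitive geometries, as listed in Theorem \ref{irr}, $\cD$ is a coupling datum, and $S_\alpha$ is the block over an irreducible, not locally symmetric manifold $N_\alpha$ which is
\begin{itemize}
\item K\"ahler, if the $\alpha$-th coupling is complex;
\item hyperk\"ahler, if it is quaternionic with $\kappa_\alpha=0$;
\item quaternion-K\"ahler with Einstein constant $(\frac12\dim N_\alpha+4)\kappa_\alpha$, if $\kappa_\alpha\neq0$.
\end{itemize}
Conversely, every such collection defines a germ of geometry, and two collections define isomorphic germs if and only if they are equivalent.
\end{thm}

\begin{thm}\label{global}
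The complete simply connected geometries are exactly the products
\[
M_1\times\dots\times M_s\times(S_1\times\dots\times S_r\times F)/A
\]
of complete simply connected primitive geometries and of a regular join of primitive blocks. The pointed geometry determines the collection up to equivalence.
\end{thm}

\begin{proof}[Proof of Theorems \ref{local} and \ref{global}]
These products are geometries of the required kind, by Theorem \ref{join} and Lemma \ref{complete}. To show that there are no others, we may assume by Proposition \ref{reduce} that $M$ is reduced. Let $\cD$ and $\iota_\alpha:S_\alpha\to M$ be given by Propositions \ref{extract} and \ref{blocks}. In the global case we take for $F$ the universal cover of the leaf of $\cV$ through $o$, which is complete.

Form $P$, $E$ and $\sigma$ as in \S\ref{sjoin}, and let $p_0\in P$ be the base point. Locally, $E$ is the pull-back of the tangent bundle of the join, and $\sigma$ is the differential of the projection. So $E$ inherits a connection $\nabla$ and tensors $T$, $R$, $R^\alpha$, $R^\cV$. By construction, the natural isometry $\Phi_0:E_{p_0}\to\TT_oM$ preserves the splittings, $T$ and $R^\cV$. We extend it by the method of Cartan, Ambrose and Hicks \cite{Hicks}.

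\smallskip
\textbf{Step 1. Development.} Let $c$ be a path in $P$ starting at $p_0$, assumed short in the local case. There are a unique path $\bar c$ starting at $o$ and a unique $\nabla$-parallel family of isometries $\Phi_t:E_{c(t)}\to\TT_{\bar c(t)}M$ extending $\Phi_0$, such that $\dot{\bar c}=\Phi_t\sigma\dot c$. In the global case, completeness ensures that they exist for all $t$.

Being parallel, $\Phi_t$ preserves the splittings, $T$ and $R^\cV$. It therefore intertwines the tensors $L^\alpha$, so it is also $D$-parallel. Let $c_\alpha$ be the component of $c$ in $S_\alpha$. Since $\iota_\alpha$ realizes $\cH_\alpha$, the paths $\bar c$ and $\iota_\alpha\circ c_\alpha$ have the same $\alpha$-development, and the curvature of $S_\alpha$ is $\iota_\alpha^*R^\alpha$. By Lemma \ref{develop}, $\Phi_t$ preserves $R^\alpha$. By \eqref{curvsum}, it preserves $R$.

\smallskip
\textbf{Step 2. Variation of the path.} Let $c(s,t)$ be a smooth family of such paths, with developments $\bar c(s,t)$ and $\Phi(s,t)$. Put
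\[
u:=\sigma\partial_tc,\qquad w:=\sigma\partial_sc,\qquad e:=\Phi^{-1}\partial_s\bar c-w,\qquad C:=\Phi^{-1}\nabla_s\Phi .
\]
We have $\nabla_tw-\nabla_su=T(u,w)$ and $\nabla_t\partial_s\bar c-\nabla_s\partial_t\bar c=T(\partial_t\bar c,\partial_s\bar c)$. As $\nabla_t\Phi=0$ and $\Phi$ preserves $T$ and $R$, it follows that
\[
\nabla_te=Cu+T(u,e),\qquad\nabla_tC=R(u,w+e)-R(u,w)=R(u,e).
\]
This is a homogeneous linear system, and $e$ and $C$ vanish at $t=0$. So $e=0$ and $C=0$.

In the global case $P$ is simply connected, and homotopies with fixed endpoints show that $\bar c(1)$ and $\Phi_1$ depend only on $c(1)$. In the local case we use radial paths in a coordinate ball. Either way we obtain a smooth map $\pi:P\to M$ and an isometry $\Phi:E\to\pi^*\TT M$ preserving $T$. Applying $e=0$ to families with moving endpoint gives $\dd\pi=\Phi\sigma$. Thus $\pi$ is a submersion whose fibres are tangent to the orbits of $\mathfrak a$, and it induces an isomorphism from the germ of the join onto the germ of $M$.

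\smallskip
\textbf{Step 3. The global quotient.} Since $P$ is complete and $\dd\pi|_E$ is isometric, every path in $M$ has $E$-horizontal lifts with arbitrary initial point in the fibre. By Ehresmann's argument, $\pi$ is a fibre bundle, locally trivialized by horizontal lifts. Its fibres are connected, because $P$ is connected and $M$ is simply connected. So they are exactly the $A$-orbits.

The group $A$ preserves $E$ and $\pi$, hence commutes with horizontal lifting. The stabilizer of a point is therefore constant along curves tangent to $E$. By (B3), $E+[E,E]=\TT P$, so by Chow's theorem any two points are joined by such a curve. All stabilizers thus equal the kernel $\Gamma$ of the action. The local trivializations are equivariant, so $\pi$ is a principal $A/\Gamma$-bundle. Hence the join is regular and isomorphic to $M$.

In both cases, Lemma \ref{bjoin} now gives $\fb(S_\alpha)=\fb_\alpha$, so the blocks are primitive. Their local description in terms of the $N_\alpha$ was given in \S\ref{sblocks}.

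\smallskip
\textbf{Step 4. Uniqueness.} The constructions of \S\ref{sdec} and \S\ref{sdata} involve no choices other than the ordering and the isomorphisms $J^\alpha$. It thus suffices to check that, applied to a product \eqref{normal} with primitive $M_j$ and $S_\alpha$, they return the given collection.

By Lemma \ref{bjoin}, the curvature decomposition consists of the $\TT M_j$, the $\cH_\alpha$ and $\cV=\TT F$. The algebra generated by the mixed torsion is $\RM$ on $\TT M_j$. On $\cH_\alpha$ it is $\FM_\alpha$, because $z_\alpha\ne0$, respectively because $\psi_\alpha(\fv)$ generates $\spo$. So we recover the $M_j$, the join, the Kostant triple of $F$, and the maps $\mu_\alpha$, which determine the couplings.

Finally, map $S_\alpha$ to the join through the slice of $P$ containing $p_0$. In the quaternionic case, lift this map to $Q$ by means of $J$. The resulting map sends $\xi_a$ to a vector lying over $\zeta_a$, and pulls $\theta$ back to $\kappa_\alpha\eta$ by (B2). It is therefore a local isomorphism of blocks into the leaf of $\mathcal S$ from Proposition \ref{blocks}. In the global case it is a covering, as $S_\alpha$ is complete. So $S_\alpha$ is recovered as well.
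\end{proof}

\section{Hermitian manifolds with parallel Bismut torsion}\label{sherm}

A parallel orthogonal almost complex structure $I$ on a geometry is integrable if and only if $T$ has type $(2,1)+(1,2)$, and $\nabla$ is then the Bismut connection of $(g,I)$ \cite{FI}.

\begin{cor}\label{btp}
Locally, and globally in the complete simply connected case, the Hermitian manifolds with parallel Bismut torsion are exactly the products of a K\"ahler manifold and of a join of primitive blocks (regular, in the global case) with the following complex structure. It is the parallel extension of $I_\fv\oplus\bigoplus_\alpha J^\alpha_i$, where:
\begin{itemize}
\item[(a)] $I_\fv$ is an orthogonal complex structure on $\fv$ commuting with $\fk$ and with all $\ad\,z_\alpha$, for which $T^F$ has type $(2,1)+(1,2)$;
\item[(b)] every quaternionic coupling $\psi_\beta$ maps $\fk$ and all $z_\alpha$ into $\RM i$, and $\psi_\beta(I_\fv v)-i\,\psi_\beta(v)\in\CM$ for all $v\in\fv$.
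\end{itemize}
All quaternionic couplings then have $\kappa_\beta>0$.
\end{cor}

\begin{proof}
A parallel $I$ commutes with $\fb$, so it preserves the curvature decomposition. The primitive factors with $T\ne0$ are excluded: they have odd dimension, or they are nearly K\"ahler $6$-manifolds, on which $I$ is $\pm$ the nearly K\"ahler structure and $T$ has type $(3,0)+(0,3)$. So the primitive factors are K\"ahler, and it remains to consider a join.

On $\cH_\alpha$, $I$ belongs to the commutant of $\fb_\alpha$, which is a division algebra containing $\cA_\alpha$. Let $L^-_v$ be the part of $L^\alpha_v$ anticommuting with $I$. The type condition on the mixed part of $T$ reads
\[
T(v,X,Y)=T(v,IX,IY)+T(Iv,IX,Y)+T(Iv,X,IY),
\]
which is equivalent to $L^-_{Iv}=IL_v^-$. For a complex coupling, the image of $L^-$ is then a complex vector space of real dimension at most $1$. So $L^-=0$ and $I=\pm J_i$. For a quaternionic coupling the commutant equals $\cA_\alpha$, so $I\in\cA_\alpha$. After applying an automorphism of $\FM_\alpha$, we have $I=J_i$ in both cases. The type condition on $T$ then amounts to the last conditions in (a) and (b).

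The curvature, transported back to $o$ along a path, differs from $R_o$ by an integral of translates of $\nabla R$. By the Ambrose--Singer holonomy theorem, the holonomy algebra is thus spanned by $\fb$ and the values of $R_o$. An endomorphism $I_\fv\oplus\bigoplus J^\alpha_i$ commutes with $\fb$, so it extends to a parallel one if and only if it commutes with the values of $R_o$.

These values always commute with $J_i$ on the complex summands. On $\fv$ and on the imaginary part of a quaternionic $\cA_\beta$, by \eqref{rho} and \eqref{rxyv}--\eqref{qq}, they act as $x$ and $\ad\,\psi_\beta(x)$ respectively, where $x$ runs through a spanning set of $\fk+\sum_\alpha\RM z_\alpha$. This gives the remaining conditions in (a) and (b).

Finally, by (b) the non-zero vector $\psi_\beta^*j$ is orthogonal to $\fk$. Hence $\kappa_\beta=B(\psi_\beta^*j,\psi_\beta^*j)>0$.
\end{proof}

\end{document}
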